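\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\TS}{\mathrm{TS}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\tw}{{}^\tau\!}

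\title{The congruence subgroup problem in higher degree via moduli of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a quaternion algebra over a global function field of characteristic $p$, the $S$-arithmetic subgroups of its norm one group are lattices in a product of $d=|S|$ trees. We show that, in degrees at most $d-c$, their cohomology with finite $p$-primary coefficients is that of their congruence completion. The constant $c$ is explicit and depends neither on $S$ nor on the level. Over $\F_q(t)$, with two ramified places, the range is optimal: completed cohomology is concentrated in degrees $0$ and $d$.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ is a smooth projective geometrically connected curve of genus $g$ over a finite field $\F_q$ of characteristic $p$, and $K$ is its function field. A semisimple $K$-group and a finite set $S$ of places give a discrete group of $S$-integral points. They also give a profinite group, the product of the groups of integral points at the other places. The congruence subgroup problem compares the finite quotients of these two groups. Here we compare their cohomology. The cohomology of a profinite group is always continuous cohomology.

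\subsection{Cohomology below the rank}

Let $D$ be a quaternion algebra over $K$, ramified at $r$ places, and let $G=\SL_1(D)$. The case $r=0$ is $G=\SL_2$. Let $S$ be a set of $d\geq1$ places at which $D$ splits. An \textbf{$S$-congruence subgroup} $\Gamma$ is the intersection of $G(K)$ with a compact open subgroup $\overline\Gamma$ of the restricted product of the $G(K_u)$, $u\notin S$. By strong approximation, $\Gamma$ is dense in $\overline\Gamma$. It acts properly on a product of $d$ trees, and cocompactly if $r>0$. We set
$$c=2g+\tfrac r2\quad\text{if }r>0,\qquad c=\max(2g,\,g+2)\quad\text{if }r=0.$$

\begin{Thm}\label{thm:main}
Let $\Gamma$ be an $S$-congruence subgroup of $G(K)$ and let $M$ be a finite discrete $\overline\Gamma$-module of $p$-power order. The restriction map
$$H^i(\overline\Gamma,M)\longrightarrow H^i(\Gamma,M)$$
is bijective for $i\leq d-c$ and injective for $i=d-c+1$.
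\end{Thm}

There is no assumption on $p$, on $q$, or on the degrees of the places. An equivalent statement is that the \textbf{completed cohomology}
$$\widetilde H^i=\varinjlim_\Gamma H^i(\Gamma,\F_p),$$
where $\Gamma$ runs over the $S$-congruence subgroups, vanishes for $0<i\leq d-c$. This form is proved in Theorem \ref{thm:completed}. When $r>0$, no range can include the degree $d$, and the best possible range is attained when $c=1$:

\begin{Thm}\label{thm:sharp}
Assume that $K=\F_q(t)$ and $r=2$. Then $\widetilde H^i\neq0$ if and only if $i=0$ or $i=d$.
\end{Thm}

We do not treat groups of higher absolute rank. When $c>1$, we leave open the degrees $d-c<i<d$.

\subsection{Pro-\texorpdfstring{$p$}{p} Sylows and congruence completions}

Loisel \cite{Lo} computes $H^1(P,\F_p)$ for the maximal pro-$p$ subgroups $P$ of quasi-split simply connected groups over local fields. He presents these groups as the local pieces of the congruence subgroup problem, and raises the question of $H^2$. Capdeboscq, Lubotzky and R\'emy \cite{CLR} use the congruence subgroup property to pass from global to local presentations. Theorem \ref{thm:main} links the two sides in higher degree. If $\overline\Gamma=\prod_u\overline\Gamma_u$, it gives
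$$H^i(\Gamma,\F_p)=\bigoplus_{\sum i_u=i}\ \bigotimes_{u\notin S}H^{i_u}(\overline\Gamma_u,\F_p)\qquad(i\leq d-c),$$
and each factor is a direct summand of the cohomology of a pro-$p$ Sylow.

In degree $1$, the theorem says that the congruence kernel has no quotient of order $p$. This is part of Serre's conjecture, which he proved for $\SL_2$ \cite{Se1}. Our concern is with the degrees $i\geq2$, where the theorem is a form of goodness in the sense of \cite[I.2.6]{Se2}. With rational coefficients, vanishing below the rank goes back to Garland \cite{Ga}, whose method does not see $p$-torsion. For $\SL_2$, Hutchinson \cite{Hu} studies $H_2$ at level one for large $S$, and Alvarado and Bravo \cite{AB} study homology relative to the cusps.

Over number fields, the size of completed cohomology below the middle degree is the subject of conjectures of Calegari and Emerton \cite{CE}. See \cite{Ca} for $\SL_N$ in the stable range and \cite{LP,Pa} for Shimura varieties. We know of no earlier result which, for a fixed group and at all levels, identifies the mod $p$ cohomology with congruence cohomology in an unbounded range of degrees.

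\subsection{Structure of the paper}

In Section \ref{sec:fibre}, we realize the quotient of the product of trees as one fibre of a map $\det:\cM\to\mathbb A$. This is the uniformization of Drinfeld \cite{Dr}. The point is that the total space $\cM$ is \emph{linear} over a moduli stack $\Bun$ of bundles, so that its functions have a polynomial degree.

A class on the special fibre spreads to nearby fibres by proper base change. Over a quasi-compact open part of $\Bun$, it is then represented by classes of bounded degree. In Section \ref{sec:purity}, we show by a depth estimate that these extend, with the same degree, over all larger open parts. This is where the bound $d-c$ appears.

In Section \ref{sec:poly}, we show that such polynomial classes are congruence classes. A polynomial of degree $b$ is spread over the divisors of degree $b$ on $X$, and only divisors supported on finite Frobenius orbits contribute. This rests on the local computations of Section \ref{sec:eval}. Section \ref{sec:end} treats the cusps and concludes. We summarize this as follows:
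$$\ref{sec:fibre}\to\ref{sec:purity}\to\ref{sec:end},\qquad \ref{sec:fibre}\to\ref{sec:eval}\to\ref{sec:poly}\to\ref{sec:end}.$$

Several tools have antecedents. Filtering the functions on the target of a Lang map is the method of Bendel, Nakano and Pillen \cite{BNP}. Lemma \ref{lem:quadric} is a rank one case, in any characteristic, of the Peter--Weyl theorem for current groups \cite{FKhM}. The proof of Lemma \ref{lem:hecke} is modelled on the use of Demazure functors in \cite{FKaM}. In characteristic $0$, Proposition \ref{prop:eval} is due to Teleman \cite{Te}. Weyl modules over symmetric powers of a curve appear in \cite{Xu}.

\section{Arithmetic quotients as special fibres}\label{sec:fibre}

Let $k$ be an algebraic closure of $\F_q$. From now on, curves, sheaves and stacks are over $k$. A \emph{place} is a place of $K$ and a \emph{point} is an element of $X(k)$. The Frobenius $F$ permutes cyclically the points above each place.

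\subsection{Torsors and bundles of rank \texorpdfstring{$2$}{2}}

\begin{Not}
Fix an order $\mathcal D$ of $D$ on the curve over $\F_q$, which is an Iwahori order at the places of $S$ and is maximal elsewhere. If $r=0$, take it equal to $M_2(\cO)$ outside $S$. Let $\cG=\SL_1(\mathcal D)$, and let $\Gamma=\cG(\cO_S)$ and $\overline\Gamma=\prod_{u\notin S}\cG(\cO_u)$.

Let $T$ be the union of $S$ and of the ramified places, and let $I$ be the set of points above $T$. Choose a point $x_u$ above each $u\in T$, and set $\Theta=\sum_{v\in S}x_v$.

Let $\Bun$ be the stack of $\cG$-torsors $\mathcal T$ on $X$, and write $\tw\mathcal T=(\mathrm{id}\times\mathrm{Frob})^*\mathcal T$. The restriction of $\tw\mathcal T$ to the formal disc at $Fx$ is the Frobenius twist of the restriction of $\mathcal T$ to the disc at $x$.

For a finite set $\Sigma$ of points, $\cG_\Sigma$ is the affine group scheme with $k$-points $\prod_{x\in\Sigma}\cG(\widehat\cO_x)$. A rational $\cG_\Sigma$-module defines a flat quasi-coherent sheaf on $\Bun$, called an \textbf{evaluation sheaf at $\Sigma$}.
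\end{Not}

\begin{Def}
Let $\mathcal J\supset\mathcal D$ be the fractional two-sided ideal equal to the inverse of the radical at the points of $\Theta$, and to $\mathcal D$ elsewhere. Twisting $\mathcal J$ by $\mathcal T$ on the left and by $\tw\mathcal T$ on the right gives a bundle $\cF$ of rank $4$ on $X\times\Bun$. The reduced norm gives a quadratic map $\det:\cF\to\cO(\Theta)$. Let $\cM$ be the stack of pairs $(\mathcal T,\phi)$ with $\phi\in H^0(X,\cF)$. It has a map
$$\det:\cM\to\mathbb A=H^0(X,\cO(\Theta)).$$
\end{Def}

\begin{Lem}\label{lem:morita}
There are line bundles $\Delta$ and $\mathcal L$, with $\deg\mathcal L=d+r/2$, having the following properties.

(1) The stack $\Bun$ classifies bundles $\cE$ of rank $2$ with an isomorphism $\det\cE\simeq\Delta$ and a line $\ell_x$ in the fibre at each $x\in I$.

(2) For $u\in T$ of degree $e$, write $x_j=F^jx_u$ and $\ell_j=\ell_{x_j}$. Then $\cF$ is the sheaf of maps $\phi:\tw\cE\to\cE\otimes\mathcal L$ such that, for each $u$,
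\begin{equation}\label{eq:cond}
\begin{aligned}
&\phi(\tw\ell_{e-1})=0\ \text{ and }\ \operatorname{im}\phi\subset\ell_0&&\text{at }x_0,\\
&\phi(\tw\ell_{j-1})\subset\ell_j&&\text{at }x_j,\ 0<j<e.
\end{aligned}
\end{equation}
\end{Lem}

\begin{proof}
By Tsen's theorem, $\mathcal D$ is the sheaf of endomorphisms of a bundle $\mathcal V$ of rank $2$ which preserve a chain of lattices at each point of $I$. Twisting $\mathcal V$ by $\mathcal T$ gives (1).

The bundle $\tw\mathcal V$ is also a $\mathcal D$-module. Up to a line bundle, it is obtained from $\mathcal V$ by moving $s_x\in\mathbb Z/2$ steps along the chain at each $x\in I$. The sum of the $s_x$ above $u$ is $1$ exactly when $D_u$ is a division algebra. Moving $\mathcal V$ by one step at $x$ changes $s_x$ and $s_{Fx}$. So we may assume that $s_x=1$ exactly at the points $x_u$ with $u$ ramified. (If $r=0$, we take $\mathcal V$ defined over $\F_q$ and trivial outside $S$.)

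The ideal $\mathcal J$ adds one step at each point of $\Theta$. Even numbers of steps can be absorbed in $\mathcal L$, and this gives \eqref{eq:cond}. Comparing determinants, we get $2\deg\mathcal L-(d+r)=d$.
\end{proof}

We denote by $\Bun^\circ$ the stack of bundles $\cE$ with determinant $\Delta$, without lines. It is smooth of dimension $3g-3$, and $\Bun$ is a $(\mathbb P^1)^I$-bundle over it.

\subsection{The fibre of determinant one}

Let $v\in S$, with uniformizer $t$. The completion of $\mathcal J$ at $x_v$ consists of the matrices $\left(\begin{smallmatrix}\alpha&t^{-1}\beta\\ \gamma&\delta\end{smallmatrix}\right)$ with $\alpha,\beta,\gamma,\delta\in k[[t]]$. Determinant $1$ forces $\beta(0)\gamma(0)=0$. So the elements of determinant $1$ form the union $\mathcal P_0\cup\mathcal P_1$ of the two maximal parahoric groups containing the Iwahori group $\mathcal B=\cG_{x_v}$.

Let $\widetilde Y_v$ be the union of the lines $\gamma\mathcal P_j/\mathcal B$, for $\gamma\in G(K_v)$ and $j=0,1$, in the affine flag variety at $x_v$. It is a nodal curve whose dual graph is the Bruhat--Tits tree. We set $\widetilde Y=\prod_{v\in S}\widetilde Y_v$ and $Y=[\widetilde Y/\Gamma]$.

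\begin{Lem}\label{lem:unif}
(1) There is a finite universal homeomorphism $Y\to\det^{-1}(1)$.

(2) If $W$ is a finite-dimensional $k[\Gamma]$-module and $\cW$ is the associated vector bundle on $Y$, then $H^i(\Gamma,W)=H^i(Y,\cW)$.
\end{Lem}

\begin{proof}
(1) Given $h\in\widetilde Y_v$, modify the trivial torsor by $h,Fh,\dots,F^{e-1}h$ at the $e$ points above $v$. Do this for all $v$, and let $\phi$ be the identity outside $S$. At $x_v$ we have $\phi=h^{-1}F^e(h)\in\mathcal P_0\cup\mathcal P_1$. This defines the map.

For $j\in\{0,1\}^S$, consider the closed substack of $\det^{-1}(1)$ on which $\phi\in\mathcal P_{j_v}$ for all $v$. These substacks cover $\det^{-1}(1)$. On the $j$-th one, $\phi$ is a descent datum for the induced torsor under the model of $G$ with the corresponding maximal parahorics. So this substack classifies such a torsor defined over $\F_q$ (see \cite{Va}), together with a line at each $x_v$; the other lines above $S$ are determined by $\phi$.

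By Lang's theorem, the triviality of $H^1(K,G)$ and strong approximation, these torsors over $\F_q$ form the quotient by $\Gamma$ of the set of vertices of type $j$. Hence the $j$-th substack is isomorphic to its preimage in $Y$.

(2) By Mayer--Vietoris, $\RG(\widetilde Y,\cO)$ is the cellular cochain complex of the product of trees. Hence it is $k$.
\end{proof}

\subsection{Coefficients}\label{sec:coeff}

Let $N$ be an effective divisor defined over $\F_q$ and disjoint from $S$. Let $\Gamma(N)$ be the kernel of the action of $\Gamma$ on $\mathcal V|_N$. These subgroups are cofinal among the $S$-congruence subgroups.

An \textbf{algebraic module} of level $N$ is a finite-dimensional representation $W$ of the algebraic group $\mathrm{GL}(\mathcal V|_N)$. It is a $\overline\Gamma$-module, and it defines a vector bundle $\cW$ on $\Bun^\circ$.

Wherever $\det\phi$ is a unit along $N$, the section $\phi$ is a descent datum for the $\mathcal D$-module attached to $\mathcal T|_N$. We get a finite \'etale Galois cover with group $(\mathcal D/N)^\times$, and a local system $\mathbb W$ of $k$-vector spaces with $\mathbb W\otimes_k\cO=\cW$. On $Y$, this is the local system attached to the $\Gamma$-module $W$.

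\begin{Lem}\label{lem:summand}
The module $k[\Gamma/\Gamma(N)]$ is a direct summand of an algebraic module.
\end{Lem}

\begin{proof}
Some finite-dimensional submodule of $\cO(\mathrm{GL}(\mathcal V|_N))$ surjects onto the functions on the finite subgroup $\Gamma/\Gamma(N)$. These form a free module, so the surjection splits.
\end{proof}

\section{Extension across the unstable strata}\label{sec:purity}

We use the following standard fact. On a smooth stack, a complex of flat quasi-coherent sheaves in degrees $\geq-m$ has no local cohomology in degrees $<n-m$ along a closed subset of codimension $\geq n$.

\subsection{Polynomial functions on \texorpdfstring{$\cM$}{M}}

The \emph{instability} of $\cE$ is the maximum of $2\deg\cA-\deg\Delta$ over its line subbundles $\cA$. For large $n$, the bundles of instability $n$ form a substack of $\Bun^\circ$ of dimension $2g-2-n$. Let $\cU_\nu\subset\Bun$ and $\cU^\circ_\nu\subset\Bun^\circ$ be the quasi-compact open substacks where the instability is at most $\nu$. For a complex $\mathcal C$ which is locally as above, we get
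\begin{equation}\label{eq:trunc}
H^i(\Bun,\mathcal C)=H^i(\cU_\nu,\mathcal C)\quad\text{for $\nu$ large in terms of $i+m$.}
\end{equation}
The same holds on $\Bun^\circ$. In particular, the cohomology of evaluation sheaves commutes with filtered colimits and with extension of $k$.

\begin{Not}
Fix an algebraic module $W$ of level $N$, and a place $y$ outside $T$ and $N$. Given $\nu$, let $E$ be a large multiple of $y$. Then $\mathbb V=H^0(X,\cF(E))$ is a vector bundle over $\cU_\nu$. Inside it, $\cM$ is the zero locus of the polar part $\mathbb V\to\Pol=H^0(X,\cF(E)/\cF)$. We view the Koszul complex of this section as a complex on $\cU_\nu$:
$$\cS=\Sym(\mathbb V^\vee)\otimes\textstyle\bigwedge\Pol^\vee=\bigoplus_{a\geq0}\cS_a.$$
Here $\mathbb V^\vee$ and $\Pol^\vee$ have polynomial degree $1$, and $\Pol^\vee$ is in cohomological degree $-1$. Enlarging $E$ changes $\cS$ by a quasi-isomorphism.
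\end{Not}

For fixed $a$, formula \eqref{eq:trunc} applies to $\cS_a$, with a bound on $\nu$ depending on $a$. We need a bound which does not depend on $a$.

\begin{Prop}\label{prop:purity}
For $\nu$ large and all $\nu'\geq\nu$, the restriction
$$H^i(\cU_{\nu'},\cS\otimes\cW)\to H^i(\cU_\nu,\cS\otimes\cW)$$
is bijective for $i\leq d-c$.
\end{Prop}

The rest of this section proves this proposition.

\subsection{Depth and dimension}

Work over $\cU_{\nu'}$. Let $\mathbb V^\circ$ be the vector bundle $\Hom(\tw\cE,\cE\otimes\mathcal L(E))$ over $\cU^\circ_{\nu'}$. Forgetting the lines gives a proper map $\pi:\mathbb V\to\mathbb V^\circ$.

\begin{Lem}\label{lem:depth}
Locally, $R\pi_*\cO$ is a bounded complex of vector bundles in degrees $\geq-2(d+r)$.
\end{Lem}

\begin{proof}
For large $E$, evaluation at the points of $I$ is surjective on $\mathbb V^\circ$. So $\pi$ is locally a smooth base change of a product, over $u\in T$, of maps $\pi_u$ described as follows. The target of $\pi_u$ is the space of $e$-tuples of $2\times2$ matrices. Its source is the vector bundle over $(\mathbb P^1)^e$ defined by \eqref{eq:cond}. The dimension of the target exceeds that of the source by $3+(e-1)-e=2$. By Grothendieck duality,
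$$R\pi_{u*}\cO=R\mathcal Hom(R\pi_{u*}\omega,\cO)[2].$$
It therefore suffices to show that $R\pi_{u*}\omega$ is in degrees $\leq0$.

Write $\cO_j(n)$ for the line bundle of degree $n$ on the $j$-th factor. At $x_0$, the condition defines the line subbundle $\cO_{e-1}(-q)\otimes\cO_0(-1)$. At $x_j$ with $j\neq0$, it defines a subbundle of corank one, with quotient $\cO_{j-1}(q)\otimes\cO_j(1)$. Hence $\omega=\bigotimes_j\cO_j(q-1)$.

Resolve the conditions at the points $x_j$, $j\neq0$, by their Koszul complex. Then $R\pi_{u*}\omega$ is computed by sums of line bundles on $(\mathbb P^1)^e$, indexed by the subsets $A\subset\{1,\dots,e-1\}$ and placed in degree $-|A|$. Such a line bundle has degree at least
$$q-1-\mathbf 1_A(j)-q\,\mathbf 1_A(j+1)$$
on the $j$-th factor. This is $\geq-1$ when $j\notin A$. So the line bundle has no cohomology in degrees $>|A|$.
\end{proof}

\begin{Lem}\label{lem:dim}
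For $\nu$ large, let $Z$ be the set of points $(\cE,\phi)$ of $\pi(\cM)$ with instability $>\nu$. Then $\dim Z\leq d+c-g-1$.
\end{Lem}

\begin{proof}
Let $\cA\subset\cE$ be the destabilizing line, with instability $n>\nu$. For degree reasons, $\phi$ maps $\tw\cA$ into $\cA\otimes\mathcal L$. The diagonal entries $\alpha$ and $\delta$ of $\phi$, on $\cA$ and on $\cE/\cA$, are sections of line bundles of degree $d+r/2$.

We claim that each of them has a zero above each $u\in T$. Suppose that $\alpha$ has none. At $x_0$, condition \eqref{eq:cond} gives $\ell_0=\cA$ and $\ell_{e-1}\neq\cA$, where $\cA$ stands for its fibre. But the other conditions show that $\ell_{j-1}=\cA$ implies $\ell_j=\cA$, a contradiction. Suppose that $\delta$ has none. Then $\ell_0\neq\cA$ and $\ell_{e-1}=\cA$, whereas $\ell_{j-1}\neq\cA$ implies $\ell_j\neq\cA$. This proves the claim.

The pairs with $\alpha=\delta=0$ form a family of dimension
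$$(2g-2-n)+(n+d+\tfrac r2+1-g)=d+\tfrac r2+g-1.$$
If $r>0$, there are no other pairs, because $d+r/2<|T|$.

If $r=0$, a nonzero diagonal entry has its divisor in a finite set. Since the Lang map of the Picard variety is finite, $\cA$ then lies in a finite set. We lose $g$ parameters and gain at most $2$, so these pairs have dimension at most $d+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:purity}]
Both the polar part and $\cW$ come from $\mathbb V^\circ$. So we must bound the local cohomology, above $\cU^\circ_{\nu'}\setminus\cU^\circ_\nu$, of the complex
$$R\pi_*\cO\otimes\textstyle\bigwedge\Pol^\vee\otimes\cW$$
on the smooth stack $\mathbb V^\circ$. This complex is supported on $\pi(\cM)$, so we may take local cohomology along $Z$. By Riemann--Roch,
$$\dim\mathbb V^\circ-\operatorname{rk}\Pol=3g-3+4(d+\tfrac r2+1-g).$$
By Lemmas \ref{lem:depth} and \ref{lem:dim}, the local cohomology is in degrees at least
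$$\dim\mathbb V^\circ-\dim Z-\operatorname{rk}\Pol-2(d+r)=2d+1-g-\dim Z\geq d-c+2.\qedhere$$
\end{proof}

\section{Cohomology of evaluation sheaves}\label{sec:eval}

In this section, $k$ may be replaced by any algebraically closed extension. For a finite free $k[[t]]$-module $\Lambda$, we write $\Lambda^*$ for its continuous $k$-dual. Thus $\Sym(\Lambda^*)$ is the ring of polynomial functions on $\Lambda$. Its part of degree $a$ is dual to the space $\TS^a\Lambda$ of symmetric tensors. Both spaces carry an action of the ring $A=k[\sigma_1,\dots,\sigma_a]$ of symmetric polynomials in $t_1,\dots,t_a$.

\subsection{Arcs of singular matrices}

For a lattice $H$ in the $2\times2$ matrices over $k((t))$, let $Q_a(H)$ be the part of degree $a$ of the quotient of $\Sym(H^*)$ by the coefficients of $\det$.

\begin{Lem}\label{lem:quadric}
(1) For generic power series $x,y,z,w$, the coefficients of $xy-zw$ form a regular sequence. So do those of $xy-tzw$.

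(2) Let $\Lambda,\Lambda'$ be free of rank $2$. Then $Q_a(\Lambda\otimes\Lambda')$ has a functorial right resolution by the Koszul complex of the $a$ operators $\sigma_m\otimes1-1\otimes\sigma_m$ on $\Sym^a(\Lambda^*)\otimes\Sym^a(\Lambda'^*)$.
\end{Lem}

\begin{proof}
(1) Give $x_i,y_i,z_i,w_i$ the weights $-i^2$, $-i^2$, $-(i+\frac12)^2$, $-(i-\frac12)^2$. The leading terms of the coefficients of $xy-zw$ are the monomials $x_my_m$ and $z_mw_{m+1}$, which are pairwise coprime. The second case follows by setting $w_0=0$.

(2) We may work with graded $k[t]$-modules. The module
$$\TS^a\Lambda=\bigoplus_j\TS^jk[t]\otimes\TS^{a-j}k[t]$$
is free over $A$, of graded rank $\sum_j\binom aj_u$. So the Koszul complex resolves the common kernel $Q'_a$ of the operators, and $Q'_a$ is dual to $\TS^a\Lambda\otimes_A\TS^a\Lambda'$.

Pull-back along $(x,y)\mapsto x\otimes y$ maps $Q_a$ to $Q'_a$. The dual map from $\TS^a\Lambda\otimes_A\TS^a\Lambda'$ to $\TS^a(\Lambda\otimes\Lambda')$ is $A$-linear, and it is an isomorphism where the $t_i$ are distinct. Hence it is injective, and $Q_a\to Q'_a$ is surjective. By (1), the equality of the Hilbert series is the identity
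$$\frac{(z^2;u)_\infty}{(z;u)_\infty^4}=\sum_{a\geq0}\Big(\sum_j\binom aj_u\Big)^2\frac{z^a}{(u;u)_a}.$$
This is a special case of Mehler's formula for the Rogers--Szeg\H o polynomials \cite{Car}.
\end{proof}

\subsection{Comparison with arc groups}

\begin{Prop}\label{prop:eval}
Let $\Sigma\supset I$ be finite and let $M$ be a rational $\cG_\Sigma$-module. The natural map $\RG(\cG_\Sigma,M)\to\RG(\Bun,M)$ is an isomorphism, and $\RG(\cG_\Sigma,k)=k$.
\end{Prop}

We need two lemmas. Let $\Lambda_1$ run over the projective line of lattices strictly between $\Lambda$ and $t\Lambda$. Since $\Lambda_1=\cO(-1)\oplus t\Lambda$, restriction is an isomorphism
\begin{equation}\label{eq:P1}
\Sym^a(\Lambda^*)\xrightarrow{\ \sim\ }\RG(\mathbb P^1,\Sym^a(\Lambda_1^*)).
\end{equation}

\begin{Lem}\label{lem:hecke}
Let $\mathcal X=\Bun$ and $x\notin I$, or let $\mathcal X=\Bun^\circ$ and $x$ be arbitrary. Let $\mathcal R$ be an evaluation sheaf at points other than $x$. Then, for $a>0$,
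$$\RG(\mathcal X,\Sym^a(\widehat\cE_x^*)\otimes\mathcal R)=0.$$
\end{Lem}

\begin{proof}
Pass to the $\mathbb P^1$-bundle $\mathcal X'$ of chains $\cE=\cE_0\supset\cE_1\supset\cE_2=\cE(-x)$. This does not change the cohomology. For $j=0,1$, remembering only $\cE_j$ makes $\mathcal X'$ a $\mathbb P^1$-bundle, and $\mathcal R$ comes from the base of this bundle. By \eqref{eq:P1}, restriction from $\Sym^a(\widehat\cE_{j,x}^*)$ to $\Sym^a(\widehat\cE_{j+1,x}^*)$ induces an isomorphism on $\RG(\mathcal X',-\otimes\mathcal R)$.

After identifying $\widehat\cE_{2,x}$ with $\widehat\cE_{0,x}$, the composite of the two restrictions is $\Sym^a(t)$. This operator is locally nilpotent and acts invertibly on the cohomology. So the cohomology is zero.
\end{proof}

\begin{Lem}\label{lem:O}
We have $\RG(\Bun^\circ,\cO)=k$.
\end{Lem}

\begin{proof}
Fix a line bundle $\cA_0$. Let $\mathcal Z$ be the stack of bundles $\cE$ with a nonzero map $\cA_0\to\cE$, up to a scalar. It is smooth, because $\mathfrak{sl}(\cE)\to\mathcal Hom(\cA_0,\cE)$ has torsion cokernel. Stratify it by the degree $j$ of the divisor $B$ of zeros of the map.

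On the $j$-th stratum, $\cE$ is an extension of $\cA'=\Delta\otimes\cA^{-1}$ by $\cA\simeq\cA_0(B)$. So this stratum is the quotient by $\mathbb G_m$ of the vector bundle stack of extensions over the symmetric power $X^{(j)}$. The extensions have weight $2$, so the cohomology of this vector bundle stack has weights $\leq0$.

The normal bundle of the stratum is $\mathcal N=H^0(\mathcal Hom(\cA_0,\cA')|_B)$, of rank $j$ and weight $-2$. Local cohomology along the stratum is filtered by the cohomology of the bundles $\Sym^m\mathcal N\otimes\det\mathcal N$. For $j>0$ it has no part of weight $0$, so it vanishes. The open stratum has cohomology $k$. Hence the union of the strata with $j\leq j_0$ has cohomology $k$, for every $j_0$.

For $\cA_0$ negative enough, $\mathcal Z$ is a projective bundle over $\cU^\circ_\nu$. By \eqref{eq:trunc}, for large $\nu$, the group $H^i(\Bun^\circ,\cO)$ injects into the cohomology of this projective bundle. This injection factors through a union of strata as above.
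\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eval}]
Using the standard injective resolution, it suffices for the first assertion to treat $M=\cO(\cG_\Sigma)$. A trivialization along the formal discs at $\Sigma$ determines the lines $\ell_x$. So $\RG(\Bun,M)$ is the cohomology on $\Bun^\circ$ of the tensor product, over $x\in\Sigma$, of the rings of functions on
$$\{\psi\in\Hom(\widehat{\mathcal V}_x,\widehat\cE_x):\det\psi=1\}.$$
Filter each ring by the degree. By Lemma \ref{lem:quadric}(1), the graded pieces are the $Q_a$. By Lemmas \ref{lem:quadric}(2) and \ref{lem:hecke}, the pieces with $a>0$ do not contribute. Thus $\RG(\Bun,M)=\RG(\Bun^\circ,\cO)=k$. The second assertion follows from the first and Lemma \ref{lem:O}.
\end{proof}

\subsection{The places of \texorpdfstring{$S$}{S}}

For a place $u$, write $\cG_u$ for the arc group at the points above $u$. Let $\widehat Y_u$ be the affine scheme of the $\phi\in\prod_{x\mid u}\widehat{\mathcal J}_x$ with $\det\phi=1$. The group $\cG_u$ acts on it by $\phi\mapsto\gamma\phi F(\gamma)^{-1}$. If $u\notin S$, Lang's theorem gives $\widehat Y_u=\cG_u/\cG(\cO_u)$. The other places contribute nothing:

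\begin{Prop}\label{prop:local}
For $v\in S$, we have $\RG(\cG_v,\cO(\widehat Y_v))=k$.
\end{Prop}

\begin{proof}
Use $\cG_v$ to make $\phi$ equal to $1$ at all points above $v$ except $x_v$. After replacing $q$ by $q^{\deg v}$, we may then assume that $v$ has degree $1$ and $\cG_v=\mathcal B$. Write $h(M)=\RG(\mathcal B,M)$.

Let $(\Lambda_j)_{j\in\mathbb Z}$, with $\Lambda_{j+2}=t\Lambda_j$, be the chain of lattices fixed by $\mathcal B$. Let $\mathcal P_j$ be the stabilizer of $\Lambda_j$. Set
$$H(i,j)=\Hom(\Lambda_i,\Lambda_j),\qquad J(j)=H(0,j)\cap H(1,j+1),$$
where $\mathcal B$ acts on the source through $F$. Then $\widehat{\mathcal J}_{x_v}=J(-1)$. By Lemma \ref{lem:quadric}(1), the ring $\cO(\widehat Y_v)$ is filtered with graded pieces $Q_a(J(-1))$. We have $h(k)=k$ by Proposition \ref{prop:eval}. It remains to show that $h(Q_a(J(-1)))=0$ for $a>0$. We write $Q$ for $Q_a$, and $Q(i,j)$ for $Q_a(H(i,j))$.

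\textbf{First step: an exact sequence.}
On $J(j)$, the first coefficient of $\det$ defines the union of the hyperplanes $H(0,j+1)$ and $H(1,j+2)$. They meet in $J(j+1)$, on which the other coefficients form a regular sequence. This gives exact sequences
$$0\to Q(J(j))\to Q(0,j+1)\oplus Q(1,j+2)\to Q(J(j+1))\to0.$$
Splicing the cases $j=-1$ and $j=0$, we get
$$0\to Q(J(-1))\to Q(0,0)\oplus Q(1,1)\xrightarrow{\partial}Q(0,1)\oplus Q(1,2)\to Q(J(1))\to0.$$
Suppose that $h(\partial)$ is an isomorphism. Since $J(1)=tJ(-1)$, the cohomology of $Q(J(-1))$ in degree $i$ is then isomorphic to its cohomology in degree $i-2$. Hence it vanishes.

\textbf{Second step: $h(\partial)$ is an isomorphism.}
By Lemma \ref{lem:quadric}(2), we may replace $Q(i,j)$ by
$$L(i,j)=\Sym^a(\Lambda_j^*)\otimes\Sym^a\big(\Hom(\Lambda_i,k[[t]])^*\big).$$
Up to signs, the components of $\partial$ are the restriction maps
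$$\lambda_j:L(j,j)\to L(j,j+1)\quad(j=0,1),$$
$$\rho_1:L(1,1)\to L(0,1),\qquad\rho_0:L(0,0)\simeq L(2,2)\to L(1,2).$$
The identification $L(0,0)\simeq L(2,2)$ comes from $(t,t^{-1})$. All these maps commute with $A\otimes A$. Since $L(j,j)$ is a $\mathcal P_j$-module, induction from $\mathcal B$ to $\mathcal P_j$ and \eqref{eq:P1} show that $h(\lambda_j)$ is an isomorphism. So we must show that $1-\theta$ is invertible on cohomology, where
$$\theta=h(\lambda_0)^{-1}h(\rho_1)h(\lambda_1)^{-1}h(\rho_0).$$

Give the coefficient of $t^m$ the degree $m$ on $\mathcal B$ and on $\Lambda_j$, and the degree $qm$ on $\Hom(\Lambda_i,k[[t]])$. The actions are homogeneous. So the cohomology of each $L(i,j)$ is graded, with degrees bounded below. Restriction maps preserve the degree, whereas $L(0,0)\simeq L(2,2)$ has degree $(1-q)a<0$. Thus $\theta$ is locally nilpotent.
\end{proof}

\section{Polynomial classes are congruence classes}\label{sec:poly}

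\subsection{Statement and local models}

Restricting functions from $\cM$ to $Y$ gives a map from $\cS_{\leq a}=\bigoplus_{b\leq a}\cS_b$ to the direct image of $\cO_Y$.

\begin{Prop}\label{prop:poly}
Fix $i$, $a$ and $W$. For $\nu$ large, the image of
$$H^i(\cU_\nu,\cS_{\leq a}\otimes\cW)\to H^i(Y\cap\cU_\nu,\cW)$$
is contained in the image of $H^i(\overline\Gamma,W)$.
\end{Prop}

Let $\Sigma$ be the set of points above $T$, $N$, $y$ and all the places of degree at most $a$. It is stable under $F$. Consider the Koszul complex of the equations $\det\phi=0$ on $\mathbb V$,
$$\mathcal K=\Sym(\mathbb V^\vee)\otimes\textstyle\bigwedge H^0(X,\cO(\Theta+2E))^\vee=\bigoplus_b\mathcal K_b,$$
where the exterior generators have polynomial degree $2$. Define $\widehat{\mathcal K}$ in the same way, using formal sections along $\Sigma$ and continuous duals. It is a complex of evaluation sheaves at $\Sigma$. Taylor expansion gives maps $\widehat{\mathcal K}_b\to\mathcal K_b$.

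\subsection{Localization on symmetric powers of the curve}

\begin{Lem}\label{lem:support}
Fix $n$. Let $\nu$ be large in terms of $n$ and $a$, and let $E$ be large in terms of $\nu$. Then, for all $b\leq a$ and all evaluation sheaves $\cW'$ at $\Sigma$, the cone of
$$\widehat{\mathcal K}_b\otimes\cW'\to\mathcal K_b\otimes\cW'$$
has no cohomology on $\cU_\nu$ in degrees $\leq n$.
\end{Lem}

\begin{proof}
We may assume that $b>0$.

\textbf{First step: a complex on $X^{(b)}\times\Bun$.}
For an affine open $U\subset X$, consider the dual Koszul complex, with terms
$$\TS^{b-2j}\big(H^0(U,\cF(E))\big)\otimes\textstyle\bigwedge^jH^0(U,\cO(\Theta+2E)).$$
Let $f\in\cO(U)$ act by $f$ on sections of $\cF(E)$ and by $f^2$ on sections of $\cO(\Theta+2E)$. This multiplicative action is homogeneous of degree $b$. It commutes with the differential, since $\det(f\phi)=f^2\det\phi$. So we have a complex of finitely generated modules over $\TS^b\cO(U)=\cO(U^{(b)})$, compatible with localization in $U$.

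We get a bounded complex $\mathcal C$ of coherent sheaves on $X^{(b)}\times\Bun$. Its terms are flat over $\Bun$, so it is perfect.

The functors $\TS^m\otimes\bigwedge^j$ preserve intersections of subspaces. So the global sections of $\mathcal C^j$ on $X^{(b)}$ are given by the same formula, with $X$ in place of $U$. Increasing $E$ twists $\mathcal C$ by an ample line bundle on $X^{(b)}$. By Serre vanishing, for large $E$, we get $\RG(X^{(b)},\mathcal C)=\mathcal K_b^\vee$ over $\cU_\nu$.

The completion of $\mathcal C$ at a divisor $B=\sum b_xx$ is the completed tensor product, over $x$, of the dual Koszul complexes of degree $b_x$ for formal sections at $x$. Let $\Sigma^{(b)}$ be the finite set of divisors supported in $\Sigma$. By Serre duality and local duality, the map $\widehat{\mathcal K}_b\to\mathcal K_b$ is
$$\RG_{\Sigma^{(b)}}(X^{(b)},\mathcal C^\vee\otimes\omega[b])\to\RG(X^{(b)},\mathcal C^\vee\otimes\omega[b]).$$
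Its cone is the cohomology of $X^{(b)}\setminus\Sigma^{(b)}$. This cone is defined on all of $\Bun$, and its Tor-amplitude is bounded below in terms of $b$ only. By \eqref{eq:trunc}, it suffices to show that the complex $\RG(\Bun,\mathcal C^\vee\otimes\cW')$ on $X^{(b)}$ vanishes outside $\Sigma^{(b)}$.

\textbf{Second step: the support.}
A quasi-coherent complex on a Noetherian scheme vanishes if all its derived fibres do. After extending $k$, it is thus enough to show that the local cohomology vanishes at each divisor $B=\sum b_xx$ which is not supported in $\Sigma$. These operations commute with $\RG(\Bun,-)$, by \eqref{eq:trunc}.

Take a point of $B$ outside $\Sigma$. It and its first $b$ images under $F$ are distinct, and they lie outside $\Sigma$. So there is a point $x\notin\Sigma$ with $b_x>0$ and $b_{Fx}=0$.

Up to a shift, the local cohomology of $\mathcal C^\vee$ at $B$ is the tensor product of the local Koszul complexes. By Lemma \ref{lem:quadric}, the factor at $x$ is quasi-isomorphic to a bounded complex whose terms are $\Sym^{b_x}(\widehat\cE_x^*)$ tensored with evaluation sheaves at $F^{-1}x\neq x$. The factor at another point $x'$ of $B$ consists of evaluation sheaves at $x'$ and $F^{-1}x'$, both different from $x$. Lemma \ref{lem:hecke} now gives the vanishing.
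\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Let $\mathcal R$ be the Koszul complex on $\mathbb V$ of the equations saying that $\phi$ has no polar part and that $\det\phi=1$. (These equations are redundant, which is harmless.) Its terms are those of $\mathcal K\otimes\bigwedge\Pol^\vee$. The terms of polynomial degree at most $a$ form a subcomplex $\mathcal R_{\leq a}$, which contains $\cS_{\leq a}$. Define $\widehat{\mathcal R}_{\leq a}$ in the same way with formal sections along $\Sigma$.

Let $\widehat Y_\Sigma$ be the product of the $\widehat Y_u$ over the places below $\Sigma$. We have a commutative diagram on $\cU_\nu$:
$$\begin{array}{ccccc}
\widehat{\mathcal R}_{\leq a}&\longrightarrow&\mathcal R_{\leq a}&\longleftarrow&\cS_{\leq a}\\
\downarrow&&\downarrow\\
\cO(\widehat Y_\Sigma)&\longrightarrow&\cO_Y.
\end{array}$$
The upper left arrow has a finite filtration whose graded pieces are the maps $\widehat{\mathcal K}_b\to\mathcal K_b$ tensored with $\bigwedge^m\Pol^\vee[m]$, for $b+m\leq a$. Since $\Pol$ and $\cW$ are evaluation sheaves at $\Sigma$, Lemma \ref{lem:support} with $n=i+a$ shows that this arrow is surjective on $H^i(\cU_\nu,-\otimes\cW)$.

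Hence the image in the statement is contained in the image of
$$H^i(\cU_\nu,\cO(\widehat Y_\Sigma)\otimes\cW)=H^i(\cG_\Sigma,\cO(\widehat Y_\Sigma)\otimes W).$$
This equality holds by \eqref{eq:trunc} and Proposition \ref{prop:eval}.

Let $C$ be the product of the groups $\cG(\cO_u)$ over the places $u\notin S$ below $\Sigma$. By Lang's theorem and Proposition \ref{prop:local}, pull-back along $[\widehat Y_\Sigma/\cG_\Sigma]\to BC$ identifies the last group with $H^i(C,W)$. The composite $Y\to[\widehat Y_\Sigma/\cG_\Sigma]\to BC$ is induced by $\Gamma\to\overline\Gamma\to C$. This proves the proposition.
\end{proof}

\section{Cohomology of congruence subgroups}\label{sec:end}

\subsection{The cusps}

In this subsection $G=\SL_2$. For a proper nonzero ideal $\mathfrak n\subset\cO_S$, let $U_{\mathfrak n}$ be the free abelian group of units congruent to $1$ modulo $\mathfrak n$. The stabilizer of $\infty\in\mathbb P^1(K)$ in $\Gamma(\mathfrak n)$ is $\mathfrak n\rtimes U_{\mathfrak n}$, where units act by their squares. The finiteness argument below is the tameness argument of Bieri and Groves \cite{BG}.

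\begin{Lem}\label{lem:cusp}
Let $0<i<d$ and $\xi\in H^i(\Gamma(N),\F_p)$. There is $N'\geq N$ such that $\xi$ vanishes on the stabilizer in $\Gamma(N')$ of every point of $\mathbb P^1(K)$.
\end{Lem}

\begin{proof}
The group $\Gamma(N)$ has finitely many orbits on $\mathbb P^1(K)$, and $\Gamma(N')$ is normal in it. After conjugating by $\SL_2(K)$, it suffices to treat the point $\infty$. By the Hochschild--Serre spectral sequence, it suffices to show that the inverse system $H_a(U_{\mathfrak n},H_b(\mathfrak n,\F_p))$ is pro-zero for $0<a+b<d$.

\textbf{Case $b=0$.}
Let $u$ be a place dividing $\mathfrak n$. An element of $K$ which is a $p$-th power in $K_u$ is a $p$-th power in $K$. Since $U_{\mathfrak n}$ is finitely generated, $U_{\mathfrak n'}$ consists of $p$-th powers in $K$ as soon as $\mathfrak n'$ is deep enough at $u$. If moreover $\mathfrak n'\subset\mathfrak n^p$, then $U_{\mathfrak n'}\subset U_{\mathfrak n}^p$. The map on $H_a(-,\F_p)$ is then zero for $a>0$.

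\textbf{Case $b>0$.}
Fix $\mathfrak n$, and let $\mathfrak a$ be the augmentation ideal of the Noetherian ring $\F_p[U_{\mathfrak n}]$.

For $1\leq j<d$, the ring $\cO_S^{\otimes j}$ is finite over $\F_p[U_{\mathfrak n}]$. Indeed, take a valuation of $\cO_S^{\otimes j}$ which is zero on the image of $U_{\mathfrak n}$. On each factor it is either non-negative, or a positive multiple of a valuation in $S$. By the unit theorem, some element of $U_{\mathfrak n}$ has positive valuation at any $j$ given places of $S$. So the second case does not occur, and the valuative criterion of integrality applies.

It follows that $\mathfrak n^{\otimes j}/\mathfrak a^m\mathfrak n^{\otimes j}$ is finite. It is therefore killed by a nonzero ideal of $\cO_S$ acting on the first factor. Thus $\mathfrak n'^{\otimes j}\subset\mathfrak a^m\mathfrak n^{\otimes j}$ for $\mathfrak n'$ small enough.

Now $M=H_b(\mathfrak n,\F_p)$ is a sum of products of exterior and divided powers of $\mathfrak n$. So it embeds functorially in $\bigoplus_{1\leq j\leq b}\mathfrak n^{\otimes j}$, and it is finitely generated over $\F_p[U_{\mathfrak n}]$. By the Artin--Rees lemma, for each $m$, the image of $H_b(\mathfrak n',\F_p)$ lies in $\mathfrak a^mM$ when $\mathfrak n'$ is small enough. By Artin--Rees again, the map $H_a(U_{\mathfrak n},\mathfrak a^mM)\to H_a(U_{\mathfrak n},M)$ is zero for large $m$.
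\end{proof}

\subsection{Vanishing of completed cohomology}

We return to an arbitrary $D$.

\begin{Thm}\label{thm:completed}
For $0<i\leq d-c$, we have $\widetilde H^i=0$.
\end{Thm}

\begin{proof}
Take a class in $H^i(\Gamma(N),\F_p)$. If $r=0$, enlarge $N$ so that it vanishes on the stabilizers of all cusps, by Lemma \ref{lem:cusp}. By Shapiro's lemma and Lemma \ref{lem:summand}, we may view it as a class $\xi\in H^i(\Gamma,W)$ for an algebraic module $W$. If $r=0$, the class $\xi$ vanishes on the stabilizer in $\Gamma$ of every cusp.

It suffices to show that $\xi$ comes from $H^i(\overline\Gamma,W)$, because a continuous class of positive degree vanishes on an open subgroup. We also view $\xi$ as a class in $H^i_{\text{\'et}}(Y,\mathbb W)$ and in $H^i(Y,\cW)$.

\textbf{First step: choice of $\nu$.}
We choose $\nu$ such that Proposition \ref{prop:purity} applies and:
\begin{itemize}
\item[(a)] the map $H^i(Y,\cW)\to H^i(Y\cap\cU_\nu,\cW)$ is injective;
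\item[(b)] the restriction of $\xi$ to $Y\cap\cU_\nu$ comes from \'etale cohomology with compact support.
\end{itemize}
If $r>0$, then $Y$ is proper, and it suffices to take $\cU_\nu\supset Y$.

Assume that $r=0$. The group $\Gamma$ is of type $FP_{d-1}$ \cite{St,BKW}, so $H^i(Y,\cW)$ is finite-dimensional. It is the inverse limit of the finite-dimensional cohomology groups of the finite unions of components of $Y$. So it injects into one of them, which gives (a).

For (b), consider the closed subset of $\widetilde Y$ where the instability exceeds some large $\nu_0$. There the destabilizing line is stable under $\phi$, so its generic fibre is a point of $\mathbb P^1(K)$. On one component of $\widetilde Y$, only finitely many such points occur, each on a closed subset. Hence $Y\setminus\cU_{\nu_0}$ is a disjoint union of quotients by stabilizers of cusps, and $\xi$ vanishes on it. The closure of $Y\cap\cU_{\nu_0}$ is proper, and any $\cU_\nu$ containing it satisfies (b).

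\textbf{Second step: extension to nearby fibres.}
Let $\cO^h$ be the henselization of $\mathbb A$ at $1$. Let $\cM^h$ be the base change to $\cO^h$ of the part of $\cM$ above $\cU_\nu$. On $\cM^h$, the determinant is a unit outside $S$, so all the covers of Section \ref{sec:coeff} are defined.

For $N'$ large, a map between two $\mathcal D$-modules in $\cU_\nu$ is determined by its restriction to $N'$. So the torsors in $\cU_\nu$, with a trivialization of their $\mathcal D$-module on $N'$, form a separated algebraic space of finite type. The cover of $\cM^h$ of level $N'$ is affine over this space. Thus $\cM^h$ is the quotient, by a finite group, of a separated algebraic space of finite type over $\cO^h$.

Choose a compactification of this space \cite{CLO}. Taking the closure in the product of its translates makes it equivariant. Apply proper base change to the extension by zero of $\mathbb W$. By (b) and Lemma \ref{lem:unif}(1), the class $\xi|_{Y\cap\cU_\nu}$ extends to a class in $H^i_{\text{\'et}}(\cM^h,\mathbb W)$.

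\textbf{Third step: passage to polynomial classes.}
Choose a linear projection $H^0(X,\cO(\Theta+2E))\to\mathbb A$. Composed with $\det$, it extends $\det:\cM\to\mathbb A$ to $\mathbb V$. This makes $\cS$ a complex of $\cO(\mathbb A)$-modules.

Near $\cM^h$ in $\mathbb V\times_{\mathbb A}\operatorname{Spec}\cO^h$, the local system $\mathbb W$ is defined. It maps to $\cW$ tensored with the Koszul complex of the polar part. As this complex is supported on $\cM^h$, the map factors through the restriction of $\mathbb W$ to $\cM^h$. By flat base change, we obtain a map
$$H^i_{\text{\'et}}(\cM^h,\mathbb W)\to H^i(\cU_\nu,\cS\otimes\cW)\otimes_{\cO(\mathbb A)}\cO^h,$$
compatible with restriction to $Y$.

On $Y$, the ring $\cO^h$ acts through its residue field $k$. Hence $\xi|_{Y\cap\cU_\nu}$ is the restriction of a class $\eta\in H^i(\cU_\nu,\cS\otimes\cW)$. Since $\cU_\nu$ is quasi-compact, $\eta$ lies in $H^i(\cU_\nu,\cS_{\leq a}\otimes\cW)$ for some $a$.

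\textbf{Last step.}
The restriction map of Proposition \ref{prop:purity} respects the polynomial degree. So $\eta$ extends to $H^i(\cU_{\nu'},\cS_{\leq a}\otimes\cW)$ for every $\nu'\geq\nu$. Take $\nu'$ large enough for Proposition \ref{prop:poly}. We find a class in $H^i(\overline\Gamma,W)$ whose restriction to $Y\cap\cU_\nu$ equals that of $\xi$. By (a) and Lemma \ref{lem:unif}(2), its image in $H^i(\Gamma,W)$ is $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let now $\Gamma$ be any $S$-congruence subgroup. The Hochschild--Serre spectral sequences of its normal congruence subgroups $\Gamma'$ give, in the limit,
$$H^a\big(\overline\Gamma,\varinjlim_{\Gamma'}H^b(\Gamma',M)\big)\Rightarrow H^{a+b}(\Gamma,M).$$
Small subgroups $\Gamma'$ act trivially on $M$. By Theorem \ref{thm:completed} and induction on the order of $M$, the rows $0<b\leq d-c$ vanish. The row $b=0$ is $H^a(\overline\Gamma,M)$.
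\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Here $c=1$, so $\widetilde H^i=0$ for $0<i<d$. A small congruence subgroup $\Gamma$ acts freely on the product of $d$ trees, so $\widetilde H^i=0$ for $i>d$. If $\widetilde H^d$ were also zero, the spectral sequence above would show that $\overline\Gamma$ has $p$-cohomological dimension at most $d$. This is impossible, because $\overline\Gamma$ contains unipotent elements of order $p$ at any split place outside $S$.
\end{proof}

\end{document}
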